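\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\D}{\mathbb D}
\newcommand{\W}{\mathcal W}
\newcommand{\Ar}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\Cat}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diam}{diam}

\title{The Willmore flow of spheres with energy up to $12\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract:} We describe the long-time behavior of the Willmore flow for all immersed spheres in $\R^3$ with energy at most $12\pi$, without symmetry assumptions. The flow neither shrinks to a point nor expands or drifts to infinity, and it has a unique limit at its maximal existence time. It converges smoothly to a round sphere, or it converges in infinite time to two tangent round spheres, or it becomes singular in finite time and is continued by one or two smooth flows which become round. The main step is a {\L}ojasiewicz inequality, with exponent $\frac12$ up to a logarithm, at two spheres joined by a degenerating catenoid.
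\end{abstract}

\noindent\textbf{Keywords:} Willmore flow, catenoid, bubbling, {\L}ojasiewicz inequality, continuation through singularities.

\noindent\textbf{MSC(2020):} 53E40 (primary), 35B40, 35B44, 53A31 (secondary).

\section{Introduction and main results}

Let $f\colon\Sigma\to\R^3$ be a smooth immersion of a closed oriented surface, with unit normal $\nu$, area measure $\mu$, total area $\Ar(f)$, second fundamental form $A$ and mean curvature $H=\operatorname{tr}A$. Its \emph{Willmore energy} is
\[
\W(f)=\frac14\int_\Sigma H^2\dd\mu .
\]
This energy is invariant under M\"obius transformations which keep the surface compact. It is at least $4\pi$, and $f$ is an embedding if $\W(f)<8\pi$ \cite{LY}. A \emph{Willmore flow} is a smooth family of immersions solving
\begin{equation}\label{eq:flow}
\partial_tf=-G_f\,\nu,\qquad G_f:=\Delta H+|A^0|^2H,
\end{equation}
where $A^0$ is the trace-free part of $A$. Along the flow, $\frac{\mathrm d}{\mathrm dt}\W=-\frac12\int G_f^2\dd\mu$.

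The energy sees neither the size nor the position of a surface. Its decay therefore does not, by itself, prevent the flow from shrinking to a point, from expanding without bound, or from having no limit at all.

For spheres with $\W\le8\pi$, Kuwert and Sch\"atzle \cite{KS01,KS02,KS04} proved smooth convergence to a round sphere, and Rupp \cite{Rupp} obtained the same for the volume-preserving flow. Tori of revolution with $\W\le 8\pi$ converge as well \cite{DMSS}. For small energy, Kuwert and Scheuer \cite{KSch} estimated the total change of the area and of the barycenter. More generally, the {\L}ojasiewicz--Simon inequality of Chill, Fa\v sangov\'a and Sch\"atzle \cite{CFS} yields convergence whenever a blow-up limit is compact.

Above $8\pi$, the flow of spheres can degenerate. Blatt \cite{Blatt} found examples with energy arbitrarily close to $8\pi$. M\"ader-Baumdicker and Seidel \cite{MBS} showed that the spheres with $\W\le12\pi$ form four regular homotopy classes, two of which contain no round sphere. Lamm and Nguyen \cite{LN} proved that a flow of spheres with $\W\le12\pi$ either becomes round or has a sequence of rescalings converging to a catenoid. Their theorem allows the scale of this catenoid to tend to zero, to a positive number or to infinity, and it does not identify a limit of the flow itself. For the flow with Dirichlet boundary conditions, the diameter can indeed become unbounded \cite{BS}.

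In this article, we settle these questions for closed spheres in the whole range $\W\le12\pi$, in which the catenoid is the only singularity model. We write $\mu_t$ for the area measure of $f_t=f(t,\cdot)$, pushed forward to $\R^3$.

\begin{thm}\label{thm:main}
Let $f\colon[0,T)\times\Sp\to\R^3$ be a maximal Willmore flow with $\W(f_0)\le12\pi$. Then there is a constant $C$ with
\begin{equation}\label{eq:area}
C^{-1}\Ar(f_0)\le\Ar(f_t)\le C\Ar(f_0)\quad\text{for all }t,\qquad
\int_0^T\|\partial_tf\|_{L^2(\mu_t)}\dd t\le C\Ar(f_0).
\end{equation}
If $\W(f_0)\le E<12\pi$, then $C$ depends only on $E$. The surfaces stay in a bounded subset of $\R^3$, and $\mu_t$ converges weakly to a measure $\mu_T\ne0$ as $t\nearrow T$. Exactly one of the following holds.
\begin{enumerate}[(i)]
\item $T=\infty$, and the flow converges smoothly to a round sphere.
\item $T=\infty$, and $\mu_T$ is the sum of the area measures of two tangent round spheres. These may coincide, and one of them may have radius zero. For some $c,C'>0$ and all $t$,
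\[
0<\W(f_t)-8\pi\le C'e^{-c\sqrt t},\qquad \max|A_{f_t}|\ge ce^{c\sqrt t}.
\]
\item $T<\infty$, and there are one or two smooth Willmore flows of embedded spheres, defined on all of $(T,\infty)$, whose area measures have a sum tending to $\mu_T$ as $t\searrow T$. Their energies add up to at most $\lim_{t\nearrow T}\W(f_t)$, and each of them converges smoothly to a round sphere as $t\to\infty$.
\end{enumerate}
\end{thm}

Thus every such sphere flows to round spheres through at most one singular time. In particular, there is no extinction and there are no blow-downs. The scale in the theorem of Lamm and Nguyen always tends to zero, and Blatt's examples with $\W\le12\pi$ have bounded diameter. We make no assertion about which of (ii) and (iii) occurs for a given initial surface, about uniqueness of the continuation in (iii), or about higher energies.

Theorem \ref{thm:main} rests on a global gradient inequality. We measure the gradient by the scale-invariant quantity
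\[
\delta(f):=\Ar(f)\,\|G_f\|_{L^2(\mu)} .
\]

\begin{thm}\label{thm:loja}
For every $E<12\pi$ there is a constant $C$ such that all immersions $f\colon\Sp\to\R^3$ with $\W(f)\le E$ satisfy
\begin{equation}\label{eq:loja}
\min\big\{|\W(f)-4\pi|,\ |\W(f)-8\pi|\big\}\le C\,\delta(f)^2\log\big(2+\delta(f)^{-1}\big),
\end{equation}
where the right hand side is zero if $\delta(f)=0$. If in addition $\W(f)\ge8\pi$, then
\begin{equation}\label{eq:repulsion}
\delta(f)\,\Ar(f)^{1/2}\max|A|\ge C^{-1}.
\end{equation}
\end{thm}

There is no Willmore sphere of energy $8\pi$ \cite{Bryant}. Hence \eqref{eq:loja} is not covered by the inequalities of \cite{CFS,Rupp,DRSS}, which hold in $W^{4,2}$-neighborhoods of smooth critical points. The almost critical surfaces at this level consist of two spheres, of arbitrary relative size, joined by a small catenoid. Our approach is to invert at the center of this neck. The two spheres then become flat discs, and the whole surface becomes a $C^1$-small graph over one fixed surface, the inverted catenoid. This surface is not critical: its first variation consists of two opposite point forces at its double point. The $L^2$-norm of the gradient turns into a weighted norm, and we test it with localized translations, rotations and dilations to control the effect of these forces.

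Several ideas used here come from earlier work. {\L}ojasiewicz inequalities near bubble trees were introduced for harmonic maps by Topping \cite{Topping}; see \cite{MRS,RWW} for later developments. Our neck estimate follows the Pohozaev method for harmonic maps \cite{LW}, with the conservation laws of \cite{Riv,Bernard}. Necks of Willmore surfaces are analyzed in \cite{BR,LR,LiYin}, and spheres joined by catenoids arise in \cite{KL,SSW}. The point forces are the residues of \cite{KS04}, and the second variation at inverted minimal surfaces is studied in \cite{Michelat}. Catenoids are glued to spheres in \cite{MBS}, and the flow is restarted from the inverted catenoid in \cite{DMRS}.

The inequality also applies to the \emph{volume-preserving Willmore flow} $\partial_tf=(-G_f+\lambda)\nu$ of \cite{Rupp}. Here $\lambda$ is the mean value of $G_f$, and the signed volume $\V(f)=-\frac13\int\la f,\nu\ra\dd\mu$ is constant.

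\begin{cor}\label{cor:vol}
Let $f\colon[0,T)\times\Sp\to\R^3$ be a maximal volume-preserving Willmore flow with $\W(f_0)\le12\pi$ and $\V(f_0)\neq0$. Then $\Ar(f_t)$ has a limit in $(0,\infty]$ as $t\nearrow T$. Suppose that this limit is finite, as is always the case if $T<\infty$. Then $\int_0^T\|\partial_tf\|_{L^2}\dd t<\infty$, and $\mu_t$ converges to a measure $\mu_T\ne0$. If moreover $T=\infty$, then either the flow converges smoothly, after reparametrization, to a round sphere, or $\mu_T$ is a pair of round spheres as in Theorem \ref{thm:main}(ii).
\end{cor}

Section \ref{sec:prelim} collects the known results which we need. Section \ref{sec:cat} deals with the variations of the energy at the inverted catenoid, and Section \ref{sec:normal} shows that degenerating almost critical spheres are graphs over it. Theorem \ref{thm:loja} is proved in Section \ref{sec:loja}, and the results on the flow in Section \ref{sec:flow}. Two elementary estimates are deferred to the appendix.

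\section{Preliminaries}\label{sec:prelim}

We write $x$ for the position vector of an immersed surface, and we understand integrals over subsets of $\R^3$ as integrals over their preimages. Constants $c,C>0$ may change from line to line. Along a sequence of surfaces, they are independent of the index.

\subsection{The first variation}

The first variation in the direction of a vector field $X$ along $f$ is
\begin{equation}\label{eq:var}
\begin{split}
\W'(f)X&=\int\Big(\tfrac12H\la\Delta X,\nu\ra-HA^{ij}\la\partial_iX,\partial_jf\ra+\tfrac14H^2g^{ij}\la\partial_iX,\partial_jf\ra\Big)\dd\mu\\
&=\frac12\int G_f\la X,\nu\ra\dd\mu .
\end{split}
\end{equation}
Let $K(x)=a+Bx$, with $B\in\mathfrak{so}(3)\oplus\R\,\mathrm{Id}$, be an infinitesimal similarity. The measure $H^2\dd\mu$ is invariant under similarities, so the first integrand in \eqref{eq:var} vanishes pointwise for $X=K$. Hence, for any function $\chi$ on the surface,
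\begin{equation}\label{eq:flux}
\W'(f)(\chi K)=\int\Big(\tfrac12H\Delta\chi\la K,\nu\ra+H\la B\nabla\chi,\nu\ra-HA(\nabla\chi,K^\top)+\tfrac14H^2\la\nabla\chi,K\ra\Big)\dd\mu .
\end{equation}
This integral only involves the support of $\nabla\chi$. We fix a smooth function $\chi_0$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\subsection{Limit surfaces}

By Simon's monotonicity formula \cite{Simon}, the function
\begin{equation}\label{eq:mono}
r\mapsto\frac{\mu(B_r(z))}{r^2}+\frac1{16}\int_{B_r(z)}H^2\dd\mu+\frac1{2r^2}\int_{B_r(z)}\la x-z,H\nu\ra\dd\mu
\end{equation}
is nondecreasing, with limit $\W(f)/4$ at infinity. Together with Simon's diameter bound and the Gauss--Bonnet theorem, this gives for spheres with $\W\le12\pi$
\begin{equation}\label{eq:basic}
\mu(B_r(z))\le Cr^2,\qquad \diam f(\Sp)\le C\Ar(f)^{1/2},\qquad \int|A|^2\dd\mu=4\W(f)-8\pi .
\end{equation}

Consider the graph of a function $u$ over the unit disc with $\|u\|_{C^2}\le1$. The equation $\Delta H=G-|A^0|^2H$ gives an interior $W^{2,2}$-bound for $H$. Schauder estimates for the mean curvature equation then yield
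\begin{equation}\label{eq:schauder}
\|u\|_{C^{2,1/2}(B_{1/2})}\le C\big(\|u\|_{C^2}+\|G\|_{L^2}\big).
\end{equation}

Now let $h_k$ be immersed spheres with $\W(h_k)\le12\pi$, and let $\Omega=\R^3$ or $\Omega=\R^3\setminus\{0\}$. Suppose that on each compact subset of $\Omega$ the curvature of $h_k$ is uniformly bounded and $\|G_{h_k}\|_{L^2}\to0$. By \eqref{eq:basic}, \eqref{eq:schauder} and the local compactness theorem \cite[Theorem 4.2]{KS01}, \cite{Breuning}, a subsequence converges in $C^2_{\rm loc}$ to a surface $V$ which is properly immersed in $\Omega$. Here convergence means that over compact subsets of $\Omega$, all of $h_k$ is a graph over $V$. By \eqref{eq:var} and elliptic regularity, $V$ is a smooth Willmore surface. We call it a \emph{limit surface} and set
\[
e(V):=\W(V)+4\pi\lim_{R\to\infty}\frac{\mu_V(B_R)}{\pi R^2}.
\]
This quantity is additive over components. Passing to the limit in \eqref{eq:mono}, first in $k$ and then in $r$, we obtain
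\begin{equation}\label{eq:e}
e(V)\le\liminf_{k\to\infty}\W(h_k).
\end{equation}

\begin{lem}\label{lem:class}
Let $V$ be a connected component of a limit surface.
\begin{enumerate}[(a)]
\item If $e(V)<8\pi$, then $V$ is part of a plane or of a round sphere.
\item If $\Omega=\R^3$ and $e(V)<12\pi$, then $V$ is a plane, a round sphere or a catenoid, with multiplicity one.
\end{enumerate}
\end{lem}

\begin{proof}
The surface $V$ has genus zero, finite total curvature and bounded area ratios. By \cite{KS07} it has finitely many ends, lying at $0$ or at $\infty$. Its image under an inversion with center off $V$ is a branched Willmore sphere of energy $e(V)$ in the sense of \cite[Section 2]{LN}, and the singular points of this sphere are among the ends of $V$. By the Li--Yau inequality, their multiplicities add up to at most $e(V)/4\pi$ over each of the points $0$ and $\infty$. In both cases of the lemma, the total multiplicity is therefore at most two.

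By \cite[Theorem 1.2]{LN}, a branched Willmore sphere with total multiplicity at most three and energy below $12\pi$ is either round or a M\"obius image of the catenoid, which has energy $8\pi$. This proves (a). A M\"obius image of the catenoid is not $C^2$ at the images of the two ends if these are finite, see \eqref{eq:ustar} below. So in (b) they lie at infinity, and $V$ is a catenoid.
\end{proof}

\subsection{Known results on the flow}

We use the following facts on Willmore flows of spheres with $\W\le12\pi$.
\begin{enumerate}[(F1)]
\item If $\W(f_0)\le8\pi$, then the flow exists for all times and converges smoothly to a round sphere \cite[Theorem 5.2]{KS04}.
\item For every sufficiently small $\tau>0$, the following holds. If $\max|A|\le M$ at time $t_0$, then the flow exists up to $t_0+2\tau M^{-4}$, and $\max|\nabla^mA|\le C(m,\tau)M^{m+1}$ on $[t_0+\tau M^{-4},t_0+2\tau M^{-4}]$. See \cite[Theorem 1.2]{KS02} and \cite[Theorem 3.5]{KS01}.
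\item If $T<\infty$, then there are $t_j\nearrow T$, $r_j\to0$ and $x_j\in\R^3$ such that $(f_{t_j}-x_j)/r_j$ converges smoothly on compact sets to a limit surface in $\R^3$ which is not flat. See \cite[Section 4]{KS01} and \cite[Section 5]{KS04}.
\end{enumerate}

\section{The inverted catenoid}\label{sec:cat}

Let $\Cat=\{(x',x_3):|x'|=\cosh x_3\}$ and $I(x)=x/|x|^2$. The set $I(\Cat)\cup\{0\}$ is the image of a $C^1$-immersion $f_*\colon\Sp\to\R^3$ with $\W(f_*)=8\pi$ and $f_*^{-1}(0)=\{p_1,p_2\}$. Near $p_i$ we use the horizontal coordinate $y\in\R^2$ as a chart. Then $f_*(y)=(y,u_i^*(y))$, where
\begin{equation}\label{eq:ustar}
u_i^*(y)=\pm|y|^2\log\frac2{|y|}+O\big(|y|^4\,|\log|y||^3\big),
\end{equation}
and this expansion may be differentiated. In particular, $f_*\in W^{2,p}$ for all $p<\infty$.

We fix a small radius $r_0$ and write $\D_i$ for the disc $\{|y|\le r_0\}$ around $p_i$. Let $\eta_i$ be a cutoff function which equals $1$ on $\D_i$ and is supported in $\{|y|<2r_0\}$. We also fix a smooth map $N\colon\Sp\to\R^3$ with $\la N,\nu_*\ra>0$ and $N=\sigma_ie_3$ on the support of $\eta_i$, where $\sigma_i=\pm1$. For $\varphi\in W^{2,2}\cap C^1(\Sp)$ with small $C^1$-norm, set
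\[
\En(\varphi):=\W(f_*+\varphi N).
\]
From now on, $\|\cdot\|$ denotes the norm of $W^{2,2}(\Sp)$.

\begin{lem}\label{lem:taylor}
The forms $\En'(0)$ and $Q:=\En''(0)$ are bounded on $W^{2,2}$, and
\begin{equation}\label{eq:garding}
Q(\psi,\psi)\ge c\|\psi\|^2-C\|\psi\|_{W^{1,4}}^2 .
\end{equation}
If $\varphi,\zeta\in W^{2,2}\cap C^1$ and $\|\varphi\|_{C^1}$ is small, then
\begin{align}
|\En'(\varphi)\zeta-\En'(0)\zeta-Q(\varphi,\zeta)|&\le C\|\varphi\|_{C^1}\|\varphi\|\|\zeta\|+C\|\varphi\|^2\|\zeta\|_{C^1},\label{eq:taylor1}\\
|\En(\varphi)-8\pi-\En'(0)\varphi|&\le C\|\varphi\|^2 .\label{eq:taylor2}
\end{align}
\end{lem}

The proof is given in the appendix. Next, let
\[
Y:=\{\psi\in W^{2,2}(\Sp):\psi(p_1)=\psi(p_2)=0\}.
\]
A logarithmic cutoff shows that $C_c^\infty(\Sp\setminus\{p_1,p_2\})$ is dense in $Y$.

\begin{lem}\label{lem:force}
We have $\En'(0)\varphi=\sum_iF_i^*\sigma_i\varphi(p_i)$, where $F_i^*:=\W'(f_*)(\eta_ie_3)=\mp4\pi$.
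\end{lem}

\begin{proof}
The surface $f_*$ is Willmore away from $p_1$ and $p_2$, so $\En'(0)$ vanishes on $Y$ by density. This gives the formula. It also shows that in the definition of $F_i^*$ we may replace $\eta_i$ by $\chi=\chi_0(|y|/\rho)$. We insert \eqref{eq:ustar} into \eqref{eq:flux} and let $\rho\to0$. All nonlinear terms tend to zero. Since $\Delta u_i^*=\mp4\log|y|+\mathrm{const}+O(|y|)$, we find
\[
F_i^*=\lim_{\rho\to0}\frac12\int_{\R^2}\Delta u_i^*\,\Delta\chi\dd y=\mp4\pi .\qedhere
\]
\end{proof}

The normal components of infinitesimal similarities along $\Cat$ form a six-dimensional space of Jacobi fields, since only the rotation about the axis is tangential. After inversion, they correspond to variations $Z_aN$ of $f_*$, where $Z_1,\dots,Z_6$ are functions on $\Sp\setminus\{p_1,p_2\}$. Jacobi fields are analytic, so the $Z_a$ are linearly independent on every open set. We can therefore fix smooth functions $\zeta_1,\dots,\zeta_6$, supported away from the supports of $\eta_1$ and $\eta_2$, with $\int Z_a\zeta_b\dd\mu_{f_*}=\delta_{ab}$. We call $\varphi$ \emph{centered} if $\int\varphi\zeta_b\dd\mu_{f_*}=0$ for all $b$.

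\begin{lem}\label{lem:coercive}
There is $c>0$ such that $Q(\psi,\psi)\ge c\|\psi\|^2$ for all centered $\psi\in Y$.
\end{lem}

\begin{proof}
First let $\psi\in C_c^\infty(\Sp\setminus\{p_1,p_2\})$. The surfaces $I\circ(f_*+t\psi N)$ form a compactly supported variation of $\Cat$, with normal speed $\hat\psi=\pm|f_*|^{-2}\la N,\nu_*\ra\psi$. By conformal invariance, their energy equals $\En(t\psi)-8\pi$. As $\Cat$ is minimal, it follows that
\[
Q(\psi,\psi)=\frac12\int_\Cat(J\hat\psi)^2\dd\mu,\qquad J=\Delta+|A|^2 .
\]
By density, $Q\ge0$ on $Y$, and every $\psi\in Y$ with $Q(\psi,\psi)=0$ satisfies $J\hat\psi=0$.

For such a $\psi$ we have $|\psi|\le C|y|^{3/4}$ near $p_i$, and hence $|\hat\psi|\le C|x|^{5/4}$ on $\Cat$. In the coordinates $(\cosh s\,e^{i\theta},s)$, the Jacobi equation reads $(\partial_s^2+\partial_\theta^2+2\cosh^{-2}s)\hat\psi=0$. For $n\ge2$, its solutions of angular frequency $n$ are combinations of $e^{\pm ns}(n\mp\tanh s)$. A nonzero combination grows like $|x|^n$ at one end at least, so these frequencies do not occur in $\hat\psi$. The solutions of frequency $0$ and $1$ form a six-dimensional space. Thus $\psi$ is a combination of the $Z_a$, and it vanishes if it is centered.

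Suppose now that $\psi_j\in Y$ are centered, with $\|\psi_j\|=1$ and $Q(\psi_j,\psi_j)\to0$. Since $Q$ is nonnegative on $Y$, any weak limit $\psi$ satisfies $Q(\psi,\psi)=0$ and is therefore zero. Hence $\psi_j\to0$ in $W^{1,4}$, which contradicts \eqref{eq:garding}.
\end{proof}

\section{Almost critical spheres}\label{sec:normal}

This section is devoted to the following normal form. Note that it puts no restriction on the relative size of the two parts which the neck separates.

\begin{prop}\label{prop:normal}
Let $f_k$ be immersed spheres with $\Ar(f_k)=1$, $\W(f_k)\le E<12\pi$, $\delta_k:=\delta(f_k)\to0$ and $\max|A_{f_k}|\to\infty$. After passing to a subsequence and applying rigid motions and reparametrizations, there are numbers $\eps_k$, comparable to $1/\max|A_{f_k}|$, such that $\tilde f_k:=I\circ(f_k/\eps_k)$ has the following properties.
\begin{enumerate}[(a)]
\item We have $\tilde f_k=f_*+\varphi_kN$, where $\varphi_k$ is centered and tends to zero in $C^1(\Sp)$ and in $C^2_{\rm loc}(\Sp\setminus\{p_1,p_2\})$.
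\item We have $|\tilde f_k|\ge c\eps_k$, and every vector field $X$ along $\tilde f_k$ satisfies
\begin{equation}\label{eq:cost}
|\W'(\tilde f_k)X|\le\delta_k\,\|\omega\la X,\nu\ra\|_{L^2(\mu_{\tilde f_k})},\qquad\omega:=\eps_k^2\,|x|^{-4}.
\end{equation}
\item Let $s_i=s_{i,k}:=\min_{\D_i}|\tilde f_k|$. Then on $\tilde f_k$,
\begin{equation}\label{eq:neck}
|x||A|\le Cw(|x|),\qquad w(r):=r^{1/2}+\sum_{i=1}^2\min\Big\{\frac r{s_i},\frac{s_i}r\Big\}^{1/2}.
\end{equation}
\end{enumerate}
\end{prop}

We prove the proposition in four steps, often omitting the index $k$.

\subsection{Inversion at the neck}

We rescale $f_k$ around a point of maximal curvature so that this maximum becomes one. A subsequence converges to a limit surface $V$ in $\R^3$ which is not flat. It has no compact component, because $\Sp$ is connected and the rescaled areas tend to infinity. By \eqref{eq:e} and Lemma \ref{lem:class}, one of its components is a catenoid. This component has $e=8\pi$, and any further one would add at least $4\pi$. So $V$ is a single catenoid.

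After rigid motions, we thus have $f_k/\eps_k\to\Cat$ in $C^2_{\rm loc}$, with $\eps_k$ comparable to $1/\max|A_{f_k}|$. Hence $\tilde f_k$ is a closed surface with $\W(\tilde f_k)=\W(f_k)$. Outside any ball around the origin, it is a graph $f_*+\varphi_kN$ with $\varphi_k\to0$ in $C^2$.

If we move $f_k/\eps_k$ by similarities, the derivatives of $\varphi_k$ with respect to the parameters converge to the corresponding combinations of the $Z_a$, uniformly on the supports of the $\zeta_b$. By the inverse function theorem, a similarity tending to the identity therefore makes $\varphi_k$ centered. We absorb it into the rigid motions and into $\eps_k$.

By \eqref{eq:basic} we have $|f_k|\le C$, and so $|\tilde f_k|=\eps/|f_k|\ge c\eps$. The map $\eps I$ takes $\tilde f_k$ to $f_k$ and has conformal factor $\eps|x|^{-2}=\omega^{1/2}$. Conformal invariance of the energy thus gives
\begin{equation}\label{eq:weighted}
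\|\omega^{-1}G_{\tilde f_k}\|_{L^2}=\|G_{f_k}\|_{L^2}=\delta_k ,
\end{equation}
which proves (b). We also note that, by \eqref{eq:basic},
\begin{equation}\label{eq:outer}
\big\|\omega|x|\big\|_{L^2(\{|x|\ge r\})}\le C\eps^2r^{-2}.
\end{equation}

For fixed small $r$ and large $k$, the set $\{|\tilde f_k|\ge r\}$ is an annulus in $\Sp$. Its complement consists of two discs $D_1(r)$ and $D_2(r)$, which we call the \emph{sheets}. Until the graph property is established, we define $s_i$ as the minimum of $|\tilde f_k|$ on $D_i(r)$. This does not depend on $r$ for large $k$, and $c\eps\le s_i\to0$.

\subsection{Flatness of the sheets}

Let $m(r)=m_k(r)$ be the maximum of $|x||A|$ on $\{|\tilde f_k|=r\}$, or zero if this set is empty.

\begin{lem}\label{lem:flat}
We have $\lim_{r\to0}\limsup_{k\to\infty}\sup_{\rho\le r}m_k(\rho)=0$. Moreover, every limit surface $V$ obtained by blowing up one sheet at points and scales tending to zero satisfies $e(V)<8\pi$.
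\end{lem}

\begin{proof}
Write $o_r(1)$ for terms which tend to zero when first $k\to\infty$ and then $r\to0$. The part of $\tilde f_k$ outside $B_{2r}$ has energy $8\pi-o_r(1)$, so each sheet $D_i(2r)$ has energy at most $E-8\pi+o_r(1)$. Near $\{r\le|x|\le2r\}$, the sheet is a horizontal graph whose scale-invariant $C^2$-norm is $o_r(1)$. We can therefore glue it there to a unit sphere with a small disc removed. This gives an immersed sphere of energy at most $E-4\pi+o_r(1)$. By \eqref{eq:e}, any blow-up $V$ of the sheet satisfies
\[
e(V)\le E-4\pi<8\pi,\qquad\W(V)\le E-8\pi<4\pi .
\]
By Lemma \ref{lem:class}(a), every such $V$ is flat.

Suppose that the first assertion fails. Along a subsequence, there are then points $z_k\to0$ of $\tilde f_k$ at which $|x||A|\ge c$. We distinguish two cases.

If $\max|x||A|\to\infty$, we take $z_k$ to be a maximum point; it still tends to zero. We rescale around $z_k$ at the scale $\rho_k=1/|A(z_k)|=o(|z_k|)$. The rescaled curvature is then bounded on compact subsets of $\R^3$.

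If $\max|x||A|$ is bounded, we rescale around the origin at the scale $\rho_k=|z_k|$. The rescaled curvature is then bounded on compact subsets of $\R^3\setminus\{0\}$.

In both cases, the points of $\tilde f_k$ which correspond to such a compact set satisfy $|x|\ge c\max\{\rho_k,\eps\}$. By \eqref{eq:weighted}, the rescaled $L^2$-norm of $G$ on it is at most $\delta_k\rho_k^2\sup\omega\le C\delta_k\to0$. Hence the sheet containing $z_k$ has a blow-up which is not flat, a contradiction.
\end{proof}

Fix $r_1$ so small that $m\le\frac12$ on $(0,r_1]$ for large $k$. On $D_i(r_1)$ we then have
\[
\nabla^2\big(\tfrac12|x|^2\big)=g+\la x,\nu\ra A\ge\tfrac12g .
\]
So $|x|$ has a unique minimum point $o_i$ on the sheet, and its sublevel sets are geodesically convex. Every point of the sheet is joined to $o_i$ by a unit speed geodesic $\gamma$, starting at $o_i$, along which $|x|$ increases and
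\begin{equation}\label{eq:geod}
\big(s_i^2+\tfrac12\ell^2\big)^{1/2}\le|\gamma(\ell)|\le s_i+\ell .
\end{equation}
Differentiating along $\gamma$, we obtain at $\gamma(\ell)$
\begin{equation}\label{eq:transport}
|\la x,\nu\ra|\le s_i+\int_0^\ell m(|\gamma|)\dd\ell',\qquad
|\nu-\nu(o_i)|\le\int_0^\ell\frac{m(|\gamma|)}{|\gamma|}\dd\ell' .
\end{equation}

\subsection{Decay of the curvature}

Flatness at each scale does not yet prevent the tangent planes from turning over many scales. The dilation identity, applied to both sheets at once, excludes this.

\begin{proof}[Proof of \eqref{eq:neck}]
For $|x|\ge r_1$, the estimate follows from $C^2$-convergence. Suppose that the maximum $M_k$ of $m/w$ on $(0,r_1]$ tends to infinity. Let it be attained at $r_k$, and set $\kappa_k:=m(r_k)$.

Since $w(r_k)=\kappa_k/M_k\to0$, we have $r_k\to0$, and so $\kappa_k\to0$ by Lemma \ref{lem:flat}. Along a subsequence, each ratio $s_i/r_k$ tends to $0$ or to $\infty$. Sheets of the second kind are invisible at the scale $r_k$. Since $\kappa_k>0$, at least one sheet is of the first kind. For these sheets, $(s_i/r_k)^{1/2}\le w(r_k)$ gives
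\begin{equation}\label{eq:small}
\eps/r_k\le Cs_i/r_k=o(\kappa_k^2).
\end{equation}

The weight satisfies $w(tr)\le\max\{t,t^{-1}\}^{1/2}w(r)$. Together with \eqref{eq:geod} and \eqref{eq:transport}, this shows that at the points of these sheets with $|x|=tr_k\le r_1$,
\begin{equation}\label{eq:growth}
|x||A|\le\kappa_k\big(t^{1/2}+t^{-1/2}\big),\qquad
\frac{|\la x,\nu\ra|}{r_k}\le o(\kappa_k)+C\kappa_k\big(t^{1/2}+t^{3/2}\big).
\end{equation}
We now rescale by $1/r_k$. By \eqref{eq:weighted} and \eqref{eq:small}, the $L^2$-norm of $G$ on compact subsets of $\R^3\setminus\{0\}$ becomes $o(\kappa_k)$. By \eqref{eq:growth}, each sheet of the first kind converges to a nonempty union of planes through the origin. As $e<8\pi$, this is a single plane with multiplicity one.

Choose a point of the sheet on the unit sphere, and take the plane through the origin parallel to the tangent plane there. Over annuli exhausting this punctured plane, the sheet is the graph of a function $\kappa_kv_{i,k}$. By \eqref{eq:growth} and \eqref{eq:schauder}, the functions $v_{i,k}$ are locally bounded in $C^{2,1/2}$. A subsequence converges in $C^2_{\rm loc}(\R^2\setminus\{0\})$ to a function $v_i$. It is biharmonic by \eqref{eq:var}, and
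\[
|\nabla^2v_i|\le|y|^{-1/2}+|y|^{-3/2},\qquad|v_i-y\cdot\nabla v_i|\le C\big(|y|^{1/2}+|y|^{3/2}\big).
\]
Each Fourier mode of a biharmonic function is a combination of integer powers of $|y|$, possibly multiplied by $\log|y|$. These bounds therefore leave only
\[
v_i(y)=(a_i\cdot y)\log|y|+b_i\cdot y,\qquad a_i,b_i\in\R^2 .
\]
By the definition of $\kappa_k$, some $|\nabla^2v_i|$ takes the value $1$ on the unit circle. Hence $\sum_i|a_i|^2>0$.

Let $\chi=\chi_0(|x|/r_k)$. Dilation invariance, \eqref{eq:cost}, \eqref{eq:outer} and \eqref{eq:small} give
\[
|\W'(\tilde f_k)(\chi x)|=|\W'(\tilde f_k)((1-\chi)x)|\le C\delta_k\eps^2r_k^{-2}=o(\kappa_k^2).
\]
On the other hand, \eqref{eq:flux} with $K=x$ is scale-invariant, and its integrand is quadratic to leading order. In polar coordinates $(r,\theta)$ adapted to $a_i$, we have
\[
\Delta v_i=\frac{2|a_i|\cos\theta}r,\qquad\partial_r^2v_i=\frac{|a_i|\cos\theta}r,\qquad v_i-r\partial_rv_i=-|a_i|r\cos\theta .
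\]
Consequently, with $\chi_0=\chi_0(r)$,
\begin{align*}
\lim_{k\to\infty}\frac{\W'(\tilde f_k)(\chi x)}{\kappa_k^2}
&=\sum_i\int_{\R^2}\Big(\tfrac12\Delta v_i\,\Delta\chi_0\,(v_i-r\partial_rv_i)-\Delta v_i\,\partial_r^2v_i\,r\chi_0'+\tfrac14(\Delta v_i)^2r\chi_0'\Big)\dd y\\
&=-\sum_i|a_i|^2\int_{\R^2}\cos^2\theta\,\Big(\Delta\chi_0+\frac{\chi_0'}r\Big)\dd y=\pi\sum_i|a_i|^2>0 .
\end{align*}
This contradiction proves \eqref{eq:neck}.
\end{proof}

\subsection{The graph property}

\begin{proof}[End of the proof of Proposition \ref{prop:normal}]
The integral $\int_0^{1}w(\rho)^{1/2}\rho^{-1}\dd\rho$ is bounded independently of $s_1$ and $s_2$. By \eqref{eq:neck}, \eqref{eq:geod} and \eqref{eq:transport}, the oscillation of $\nu$ on $D_i(r)$ is therefore at most $C\sup_{\rho\le r}m(\rho)^{1/2}$. This is $o_r(1)$ by Lemma \ref{lem:flat}. Since $\nu=\sigma_ie_3+o_r(1)$ on the boundary of the sheet, the same holds on all of it.

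For small $r$ and large $k$, the horizontal projection is thus a local diffeomorphism of the closed disc $\overline{D_i(r)}$. It is injective on the boundary, and hence injective. So the sheet is a horizontal graph with gradient $o_r(1)$. This extends $\varphi_k$ to all of $\Sp$, with $\varphi_k\to0$ in $C^1$. It also shows that the two definitions of $s_i$ agree.
\end{proof}

\section{Proof of the gradient inequality}\label{sec:loja}

We need a Poincar\'e inequality adapted to the weight $\omega$. Let $\D=\{|y|\le r_0\}$, let $\eps>0$ be small, and put $L=\log(1/\eps)$. For $v\in W^{2,2}(\D)$, let $\ell_v$ be the mean value of $\nabla v$ over $\{|y|\le\eps\}$, and set
\[
v^\flat(y):=v(y)-v(0)-\ell_v\cdot y,\qquad
[v]:=\Big\|\frac{\eps^2}{(\eps+|y|)^4}\big(|v^\flat|+|y||\nabla v^\flat|\big)\Big\|_{L^2(\D)} .
\]

\begin{lem}\label{lem:poincare}
We have $[v]\le C\|v\|_{W^{2,2}}$, $|\ell_v|\le CL^{1/2}\|v\|_{W^{2,2}}$ and $[u_i^*]\le C\eps L$.
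\end{lem}

The proof is given in the appendix.

\begin{proof}[Proof of Theorem \ref{thm:loja}]
By scaling, we may assume $\Ar(f)=1$. If $\delta(f)=0$, then $f$ is a round sphere \cite{Bryant}. Both inequalities are trivial if $\delta(f)$ is bounded away from zero, since $\max|A|^2\ge8\pi$ by \eqref{eq:basic}. Arguing by contradiction, it is therefore enough to consider a sequence $f_k$ with $0<\delta_k\to0$, and to prove the inequalities along a subsequence with a constant independent of $k$.

Suppose first that $\max|A_{f_k}|$ is bounded. Then a subsequence converges in $C^2$ to a Willmore sphere, which is round by \cite{Bryant}. In particular, $\W(f_k)\to4\pi$, so \eqref{eq:repulsion} is not at issue. The equation $\Delta H=G-|A^0|^2H$ and the Poincar\'e inequality give
\[
\|\nabla H\|_{L^2}\le C\delta_k+o(1)\|A^0\|_{L^2}.
\]
The Codazzi equation yields $\int(|\nabla A^0|^2+2K_g|A^0|^2)\dd\mu=\frac12\int|\nabla H|^2\dd\mu$, and the Gauss curvature $K_g$ is bounded below by a positive constant. Hence $\W(f_k)-4\pi=\frac12\|A^0\|_{L^2}^2\le C\delta_k^2$.

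We may now assume that Proposition \ref{prop:normal} applies. We omit the index $k$ and put $L=\log(1/\eps)$ and $\Lambda=\log(1/\delta)$. On the support of $\eta_i$ we have $\tilde f(y)=(y,u_i(y))$ with $|\nabla u_i|\le1$. Let
\[
q_i:=\tilde f(p_i)=u_i(0)e_3,\qquad u_i(0)=\sigma_i\varphi(p_i).
\]
Then $|q_i|\le2s_i$, and
\begin{equation}\label{eq:omega}
\omega\le\frac{C\eps^2}{(s_i+|y|)^4}\le\frac{C\eps^2}{(\eps+|y|)^4}\quad\text{on }\D_i,\qquad\omega\le C\eps^2\quad\text{outside }\D_1\cup\D_2 .
\end{equation}

\medskip\noindent\emph{Step 1: Translations bound the size of the neck.}
Let $F_i:=\W'(\tilde f)(\eta_ie_3)$. By \eqref{eq:flux}, this is an integral over the support of $\nabla\eta_i$, where $\varphi\to0$ in $C^2$. Hence
\begin{equation}\label{eq:Fi}
F_i\to F_i^*,\qquad|F_i-F_i^*|\le C\|\varphi\| .
\end{equation}
By \eqref{eq:cost} and \eqref{eq:omega}, we also have $|F_i|\le C\delta\eps^2s_i^{-3}$. Since $|F_i^*|=4\pi$, this gives $s_i^3\le C\delta\eps^2$. Recalling that $s_i\ge c\eps$, we conclude that
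\begin{equation}\label{eq:sizes}
\eps\le C\delta,\qquad|\varphi(p_i)|\le2s_i\le C\delta,\qquad s_i\le C\eps^{2/3}.
\end{equation}
The first of these bounds is \eqref{eq:repulsion}.

Now set $\psi:=\varphi-\sum_i\varphi(p_i)\eta_i$. This is a centered element of $Y$, with $\|\psi\|_{C^1}\to0$ and $\|\varphi-\psi\|\le C\delta$. On $\D_i$ we write $\psi N=v_ie_3$, so that $u_i=u_i^*+u_i(0)+v_i$. Lemma \ref{lem:poincare} gives
\begin{equation}\label{eq:ui}
[u_i]\le C(\|\psi\|+\eps L).
\end{equation}

\medskip\noindent\emph{Step 2: Rotations.}
For a horizontal vector $b$, consider the infinitesimal rotation
\[
K_i^b(x):=\la b,x-q_i\ra e_3-\la e_3,x-q_i\ra b .
\]
We claim that
\begin{equation}\label{eq:torque}
|\W'(\tilde f)(\eta_iK_i^b)|\le C|b|\min\{\delta,\eps^{1/6}\}\le C|b|\,\delta\Lambda^{1/2}L^{-1/2}.
\end{equation}
On the support of $\eta_i$ we have $|K_i^b|\le C|b||y|$. So the bound by $C|b|\delta$ follows from \eqref{eq:cost} and \eqref{eq:omega}.

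For the other bound, put $\rho=\eps^{1/3}$. Let $\chi=\chi_0(|x|/\rho)$ on $\D_i$, extended by zero. By \eqref{eq:neck} and \eqref{eq:sizes}, we have $|x||A|\le C\eps^{1/6}$ on the support of $\nabla\chi$. Thus \eqref{eq:flux} gives $|\W'(\tilde f)(\chi K_i^b)|\le C|b|\eps^{1/6}$. By \eqref{eq:cost} and \eqref{eq:outer}, the remaining field $(\eta_i-\chi)K_i^b$ contributes at most $C|b|\delta\eps^2\rho^{-2}$.

The second inequality in \eqref{eq:torque} is clear if $\eps^{1/6}\ge\delta$, since then $L\le6\Lambda$. Otherwise, it follows because $t\mapsto t\log^{1/2}(1/t)$ is increasing near zero.

\medskip\noindent\emph{Step 3: The size of the graph.}
Let $b_i\in\R^2$ solve $b_i+(b_i\cdot\ell_{u_i})\ell_{u_i}=\ell_{v_i}$. Then $|b_i|\le|\ell_{v_i}|$, and so
\begin{equation}\label{eq:bi}
|b_i|\le C\min\{1,\ L^{1/2}\|\psi\|\}.
\end{equation}
With $n=(-\nabla u_i,1)$ and $v_i(0)=0$, we compute on $\D_i$
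\begin{align*}
\la v_ie_3-K_i^{b_i},n\ra&=v_i-b_i\cdot y-(u_i-u_i(0))\,b_i\cdot\nabla u_i\\
&=v_i^\flat+O\big(|b_i|\,(|u_i^\flat|+|y||\nabla u_i^\flat|)\big).
\end{align*}
Hence, by \eqref{eq:omega}, \eqref{eq:ui} and \eqref{eq:bi}, the field $X=\psi N-\sum_i\eta_iK_i^{b_i}$ satisfies
\[
\|\omega\la X,\nu\ra\|_{L^2}\le C\|\psi\|+C\sum_i|b_i|(\|\psi\|+\eps L)\le C(1+\eps L^{3/2})\|\psi\|\le C\|\psi\| .
\]
Combining this with \eqref{eq:cost}, \eqref{eq:torque} and \eqref{eq:bi}, we find
\[
|\En'(\varphi)\psi|\le|\W'(\tilde f)X|+\sum_i|\W'(\tilde f)(\eta_iK_i^{b_i})|\le C\delta\Lambda^{1/2}\|\psi\| .
\]
We have $\En'(0)\psi=0$ by Lemma \ref{lem:force}. Therefore Lemma \ref{lem:coercive} and \eqref{eq:taylor1} give
\[
c\|\psi\|^2\le Q(\varphi,\psi)+C\delta\|\psi\|\le C\delta\Lambda^{1/2}\|\psi\|+o(1)\big(\|\psi\|^2+\delta^2\big).
\]
After absorbing, we obtain
\begin{equation}\label{eq:H2}
\|\varphi\|+\|\psi\|\le C\delta\Lambda^{1/2}.
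\end{equation}

\medskip\noindent\emph{Step 4: The dilation bounds the linear term.}
So far, we only know that $\En'(0)\varphi=\sum_iF_i^*u_i(0)$ is $O(\delta)$. To improve this, we test with $X=x-\sum_i\eta_iq_i$. Dilation invariance gives $\W'(\tilde f)X=-\sum_iF_iu_i(0)$. On $\D_i$ we have
\[
\la X,n\ra=u_i-u_i(0)-y\cdot\nabla u_i=u_i^\flat-y\cdot\nabla u_i^\flat .
\]
Note that $\eps L\le C\delta\Lambda$ by \eqref{eq:sizes}. Using \eqref{eq:cost}, \eqref{eq:ui} and \eqref{eq:H2}, we get
\[
\Big|\sum_iF_iu_i(0)\Big|\le C\delta\big([u_1]+[u_2]+\eps^2\big)\le C\delta^2\Lambda .
\]
By \eqref{eq:Fi}, \eqref{eq:sizes} and \eqref{eq:H2}, replacing $F_i$ by $F_i^*$ changes the left hand side by at most $C\delta^2\Lambda^{1/2}$. Finally, \eqref{eq:taylor2} yields
\[
|\W(f)-8\pi|=|\En(\varphi)-8\pi|\le|\En'(0)\varphi|+C\|\varphi\|^2\le C\delta^2\Lambda .\qedhere
\]
\end{proof}

\section{Convergence of the flow}\label{sec:flow}

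For $z\in[4\pi,12\pi]$, let $d$ be the distance from $z$ to $\{4\pi,8\pi\}$, and set
\[
\Phi(z):=\Big(\frac d{\log(2+1/d)}\Big)^{1/2}.
\]
The function $1/\Phi$ is integrable on $[4\pi,12\pi]$. Theorem \ref{thm:loja} implies
\begin{equation}\label{eq:Phi}
\delta(f)\ge c(E)\,\Phi(\W(f))\qquad\text{if }\W(f)\le E<12\pi .
\end{equation}
Indeed, this is immediate from \eqref{eq:loja} if $\delta\ge d$. If $\delta<d$, then \eqref{eq:loja} gives $\delta\le C\delta^{3/2}$, so that $\delta$ is bounded below.

\subsection{Finite length}

\begin{proof}[Proof of the first part of Theorem \ref{thm:main}]
By \cite{Bryant}, the only stationary solutions with $\W\le12\pi$ are round spheres. So we may assume that the energy is strictly decreasing and, after a short time, at most $E<12\pi$.

We have $|\frac{\mathrm d}{\mathrm dt}\Ar|\le C\|G\|_{L^2}$. By \eqref{eq:Phi},
\[
\Big|\frac{\mathrm d}{\mathrm dt}\log\Ar\Big|\le\frac{C\|G\|_{L^2}}{\Ar}=\frac{C\|G\|_{L^2}^2}{\delta}\le-\frac C{\Phi(\W)}\frac{\mathrm d\W}{\mathrm dt}.
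\]
The right hand side is integrable in time, with a bound depending only on $E$. This proves the bounds on the area in \eqref{eq:area}, and then also the bound on $\int\|G\|_{L^2}\dd t$.

For a bounded function $h\in C^1(\R^3)$ with bounded gradient, we have
\begin{equation}\label{eq:test}
\Big|\frac{\mathrm d}{\mathrm dt}\int h\dd\mu_t\Big|\le C\big(\|h\|_\infty+\Ar^{1/2}\|Dh\|_\infty\big)\|\partial_tf\|_{L^2}.
\end{equation}
Hence all these integrals converge as $t\nearrow T$. Take $t_0$ close to $T$, and let $h$ have compact support, with $|h|,|Dh|\le1$ and $h=1$ on $f_{t_0}(\Sp)$. Then \eqref{eq:test} shows that $f_t(\Sp)$ meets the support of $h$ for all $t\ge t_0$. The diameters are bounded by \eqref{eq:basic}, so the surfaces stay in a bounded set. Thus $\mu_t$ converges weakly to a measure of mass $\lim_{t\nearrow T}\Ar(f_t)>0$.
\end{proof}

\subsection{Infinite existence time}

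\begin{proof}[Proof of Theorem \ref{thm:main} for $T=\infty$]
Since $\int_0^\infty\|G\|_{L^2}^2\dd t<\infty$ and the area is bounded, there are $t_k\to\infty$ with $\delta(f_{t_k})\to0$. By \eqref{eq:loja}, the energy converges to $4\pi$ or to $8\pi$. In the first case, (F1) gives (i).

Assume that the limit is $8\pi$. By \eqref{eq:repulsion}, Proposition \ref{prop:normal} applies to the surfaces $f_{t_k}$, normalized to area one. Since $s_i\ge c\eps$, we may assume that $\eps/s_i\to2R_i\in[0,\infty)$.

The rescaled sheet $\tilde f_k/s_i$ converges in $C^1_{\rm loc}$ to a horizontal plane at distance one from the origin. The corresponding part of the original surface is $(\eps/s_i)\,I(\tilde f_k/s_i)$. It therefore converges to a round sphere of radius $R_i$ which is tangent to the horizontal plane at the origin. No further area survives in the limit. Indeed, the part of the sheet where $|\tilde f_k|\ge Rs_i$ corresponds to points in a ball of radius $C/R$, the annulus between the sheets corresponds to points in a ball of radius $C\eps$, and \eqref{eq:basic} applies. Undoing the rigid motions, which range in a compact set, we see that $\mu_T$ has the form stated in (ii).

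By \eqref{eq:Phi} and \eqref{eq:area}, the function $U(t)=\W(f_t)-8\pi>0$ satisfies $U'\le-cU/\log(2+1/U)$ for large $t$. Integration gives $U(t)\le Ce^{-c\sqrt t}$.

Finally, fix $t$ and let $M=\max|A_{f_t}|$. By (F2), we have $\max|A|\le CM$ on a later time interval of length $cM^{-4}$. On this interval, $\|G\|_{L^2}\ge c/M$ by \eqref{eq:repulsion}. Hence $U(t)\ge cM^{-6}$, which gives the lower bound for the curvature in (ii).
\end{proof}

\subsection{Continuation past a finite singular time}

We first show that the flow can be started from limits of spheres with energy below $8\pi$.

\begin{lem}\label{lem:restart}
Let $h_j$ be immersed spheres in a bounded subset of $\R^3$, with $\W(h_j)\le E'<8\pi$, whose area measures converge to $\mu\ne0$. Then there is a Willmore flow $h\colon(0,\infty)\times\Sp\to\R^3$ of embeddings with $\W(h(t))\le\liminf_j\W(h_j)$, whose area measures tend to $\mu$ as $t\searrow0$. It converges smoothly to a round sphere as $t\to\infty$.
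\end{lem}

\begin{proof}
We may assume that $\W(h_j)$ converges. By (F1), the flows $h_j(t)$ starting at $h_j$ are global. By \eqref{eq:area}, their areas lie in a fixed compact subset of $(0,\infty)$. By \eqref{eq:test} and the Cauchy--Schwarz inequality, their area measures are $\frac12$-H\"older continuous in time when tested with a $C^1$-function, uniformly in $j$.

For $n\in\mathbb N$, choose $t_{j,n}\in(0,1/n)$ with $\|G_{h_j(t_{j,n})}\|_{L^2}^2\le Cn$. For fixed $n$, the curvature of $h_j(t_{j,n})$ is bounded uniformly in $j$. Otherwise, rescaling at the maximum would give a limit surface with $e<8\pi$ which is not flat and has no compact component, contrary to Lemma \ref{lem:class}.

By (F2), there is $\tau_n\in(0,1/n)$ such that all derivatives of the curvature are bounded at the times $t_{j,n}+\tau_n$. Along a diagonal subsequence, these times converge to some $t_n\le2/n$, and the corresponding surfaces converge smoothly after reparametrization. The limit has energy at most $E'$. By (F1), it generates a flow $h^n$ on $[t_n,\infty)$ which converges smoothly to a round sphere.

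By continuous dependence on the initial datum, $h_j(t)$ converges smoothly to $h^n(t)$ for every $t>t_n$, after reparametrization. So any two of the flows $h^n$ are embeddings with the same image at all common times. As they move in the normal direction, they differ by a diffeomorphism which does not depend on time. They therefore combine to a flow on $(0,\infty)$. The uniform H\"older estimate shows that it attains $\mu$ as $t\searrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $T<\infty$]
Let $t_j,r_j,x_j$ be as in (F3). The area is bounded below, so the blow-up has no compact component. As in Section \ref{sec:normal}, it is a single catenoid.

Choose $R_j\to\infty$ so slowly that $R_jr_j\to0$ and that the following holds. Over the annulus with radii $R_j$ and $2R_j$, both ends of the rescaled neck are graphs whose scale-invariant $C^2$-norms tend to zero. We remove the neck, which separates $\Sp$ into two discs. We close up each disc by multiplying its graph function by $1-\chi_0(|y|/R_j)$ and inserting a flat disc. This gives two immersed spheres $h_j^1$ and $h_j^2$ with
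\[
\W(h_j^1)+\W(h_j^2)\le\W(f_{t_j})+o(1).
\]
Each has energy at least $4\pi$, and hence at most $E-4\pi+o(1)$, where $E-4\pi<8\pi$.

The surgery changes the area measure by a measure of total variation $O(R_j^2r_j^2)$. Along a subsequence, the energies of $h_j^1$ and $h_j^2$ converge, and their area measures converge to measures $\mu^1$ and $\mu^2$ with $\mu^1+\mu^2=\mu_T$. We apply Lemma \ref{lem:restart} to each nonzero $\mu^i$ and shift time by $T$. This gives (iii).
\end{proof}

\subsection{The volume-preserving flow}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
Along this flow, $\frac{\mathrm d}{\mathrm dt}\W=-\frac12\|\partial_tf\|_{L^2}^2$. Stationary solutions with $\V\ne0$ are Willmore surfaces \cite[Lemma 2.6]{Rupp}, and hence round. So we may again assume that the energy is strictly decreasing and at most $E<12\pi$.

Let $\iota:=|\V|\Ar^{-3/2}$. This ratio is bounded above by \eqref{eq:basic}. For any point $p$ of the surface, \cite[Lemma 4.3]{Rupp} gives $3\lambda\V=-\int\la\partial_tf,f-p\ra\dd\mu$. With \eqref{eq:basic}, it follows that
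\[
\|G\|_{L^2}\le\|\partial_tf\|_{L^2}+|\lambda|\Ar^{1/2}\le C\iota^{-1}\|\partial_tf\|_{L^2}.
\]
By \eqref{eq:Phi}, we thus have $\Ar\|\partial_tf\|_{L^2}\ge c\,\iota\,\Phi(\W)$, and therefore
\[
\Big|\frac{\mathrm d\iota}{\mathrm dt}\Big|\le\frac{C\iota\,\|\partial_tf\|_{L^2}}{\Ar}\le-\frac C{\Phi(\W)}\frac{\mathrm d\W}{\mathrm dt}.
\]
Hence $\iota$ converges, and the area has a limit in $(0,\infty]$. The bound $\Ar(f_t)\le\Ar(f_0)+Ct^{1/2}$ shows that this limit is finite if $T<\infty$.

If the limit is finite, then $\iota$ is bounded below, and the last display gives finite length. The convergence of $\mu_t$ follows from \eqref{eq:test} as before. If $T=\infty$, we again find $t_k\to\infty$ with $\delta(f_{t_k})\to0$, so the energy tends to $4\pi$ or to $8\pi$. In the first case, we apply \cite[Theorem 1.2]{Rupp}. In the second case, we identify $\mu_T$ as in the proof of Theorem \ref{thm:main}.
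\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lem:taylor} and \ref{lem:poincare}}

\begin{proof}[Proof of Lemma \ref{lem:taylor}]
With respect to a smooth background metric, we have $\W(F)=\int(a(\nabla F)\cdot\nabla^2F)^2$, where $a$ depends smoothly on the base point and on $\nabla F$. For $F=f_*+\varphi N$, $\Psi=\psi N$ and $Z=\zeta N$, it follows that
\[
\En''(\varphi)(\psi,\zeta)=\int c_0\,\nabla^2\Psi\,\nabla^2Z+c_1\,\nabla^2F\,(\nabla^2\Psi\,\nabla Z+\nabla\Psi\,\nabla^2Z)+c_2\,\nabla^2F\,\nabla^2F\,\nabla\Psi\,\nabla Z,
\]
where the $c_l$ are smooth functions of $\nabla F$. Recall that $\nabla^2f_*\in L^4$ and $W^{2,2}\subset W^{1,4}$. Hence $\En'(0)$ and $Q$ are bounded on $W^{2,2}$.

The principal part of $Q(\psi,\psi)$ is $\frac12\int\la N,\nu_*\ra^2(g_*^{ij}\nabla_i\nabla_j\psi)^2\dd\mu_{f_*}$. All other terms are bounded by $C\|\psi\|\|\psi\|_{W^{1,4}}$. Since $g_*$ is continuous, the elliptic $L^2$-estimate gives \eqref{eq:garding}.

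To prove \eqref{eq:taylor1}, we compare $\En''(t\varphi)(\varphi,\zeta)$ with $Q(\varphi,\zeta)$ for $0\le t\le1$. The change of the coefficients $c_l$ contributes at most $C\|\varphi\|_{C^1}\|\varphi\|\|\zeta\|$. With $P=\varphi N$, the remaining terms are bounded pointwise by multiples of
\[
|\nabla^2P|^2|\nabla Z|,\qquad|\nabla^2P||\nabla P||\nabla^2Z|,\qquad|\nabla^2f_*||\nabla^2P||\nabla P||\nabla Z| .
\]
The integral of the first is at most $C\|\varphi\|^2\|\zeta\|_{C^1}$. The integrals of the other two are at most $C\|\varphi\|_{C^1}\|\varphi\|\|\zeta\|$. Integrating in $t$ gives \eqref{eq:taylor1}. Applying this estimate at $t\varphi$ with $\zeta=\varphi$ and integrating once more gives \eqref{eq:taylor2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poincare}]
Let $B^j$ be the disc of radius $\rho_j=\min\{2^j\eps,r_0\}$, where $j$ runs from $0$ to the first index with $\rho_j=r_0$. Let $\ell_j$ be the mean value of $\nabla v$ on $B^j$, and put $n_j=\|\nabla^2v\|_{L^2(B^j)}$. The scaled Sobolev and Poincar\'e inequalities give
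\[
\sup_{B^j}|v-v(0)-\ell_j\cdot y|+\|\nabla v-\ell_j\|_{L^2(B^j)}\le C\rho_jn_j,\qquad|\ell_j-\ell_{j-1}|\le Cn_j .
\]
Hence $\|v^\flat\|_{L^2(B^j)}+\rho_j\|\nabla v^\flat\|_{L^2(B^j)}\le C(j+1)\rho_j^2n_j$. The weight is at most $C4^{-j}\rho_j^{-2}$ on $B^j\setminus B^{j-1}$, where $B^{-1}=\emptyset$. Therefore
\[
[v]\le C\sum_j(j+1)4^{-j}n_j .
\]
This proves the first estimate. It also proves the third, because $n_j\le C2^j\eps L$ for $v=u_i^*$ by \eqref{eq:ustar}.

For the second estimate, we use that $\|\nabla v\|_{L^q}\le Cq^{1/2}\|v\|_{W^{2,2}}$ for all $q\ge2$. H\"older's inequality gives $|\ell_v|\le C\eps^{-2/q}\|\nabla v\|_{L^q}$, and we choose $q=L$.
\end{proof}

\end{document}
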